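\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\pa{\partial}
\def\vep{\varepsilon}
\def\si{\sigma}
\def\al{\alpha}
\def\les{\lesssim}
\allowdisplaybreaks

\begin{document}

\title{Decay and modified scattering for the 3D Yang-Mills-Vlasov system with large Yang-Mills field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time behavior of the Yang-Mills-Vlasov system for massive particles in three space dimensions, with an arbitrary compact gauge group. We prove that the curvature and the particle density decay at the same rates as for the Vlasov-Maxwell system, and that the distribution scatters along modified trajectories which depend on the color. The initial Yang-Mills field is Coulomb outside a ball, and both its size and its charge are arbitrary. The initial distribution is small, has bounded spatial support and decays polynomially in the momentum.
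\end{abstract}

\section{Introduction}

Let $G$ be a compact Lie group, $\g$ its Lie algebra and $\langle\cdot,\cdot\rangle$ an invariant inner product on $\g$. We consider the Cauchy problem for the Yang-Mills-Vlasov (YMV) system
\begin{equation}\label{YMV}
\left\{\begin{array}{l}
\pa_tf+\hat v\cdot\nabla_xf+\langle q,E+\hat v\times B\rangle\cdot\nabla_vf-[A_0+\hat v\cdot A,q]\cdot\nabla_qf=0,\\[2pt]
D^\nu F_{\mu\nu}=J_\mu,\\[2pt]
A_i(0,x)=\mathring A_i,\quad E(0,x)=\mathring E,\quad f(0,x,v,q)=f_0
\end{array}\right.
\end{equation}
in $\R^{1+3}$ with the metric $\eta=\mathrm{diag}(-1,1,1,1)$. Here $A_\mu$ is a $\g$-valued connection and
\[
D_\mu=\pa_\mu+[A_\mu,\cdot],\quad F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu],\quad E_i=F_{i0},\quad F_{ij}=\epsilon_{ijk}B_k .
\]
The particles have unit mass, momentum $v\in\R^3$, energy $v^0=\sqrt{1+|v|^2}$ and speed $\hat v=v/v^0$. Their color $q$ ranges over a fixed closed $\mathrm{Ad}$-invariant submanifold $\cO$ of $\g$ contained in $\{|q|\le1\}$, for instance an adjoint orbit, with the induced measure $dq$. The current is
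\[
J^\mu(t,x)=\int_{\cO}\int_{\R^3}q\,\hat v^\mu f(t,x,v,q)\,dvdq,\qquad \hat v^0=1 .
\]
Smooth data are called admissible if $\pa_i\mathring E_i+[\mathring A_i,\mathring E_i]=J^0(0,\cdot)$.

The YMV system is the kinetic form of Wong's equations \cite{Wong} and is a classical model of the quark-gluon plasma. For $G=U(1)$ and $\cO=\{1\}$ it is the relativistic Vlasov-Maxwell system. In that case global regularity for large compactly supported distributions was recently announced in \cite{OpenAI}, and the long time behavior of dilute plasmas is well understood. Glassey-Strauss \cite{GS87} proved decay for small compactly supported data. Schaeffer \cite{Sch} allowed unbounded momenta, and Bigorgne \cite{B18} and Wang \cite{Wang} removed all assumptions on the support. Wei-Yang \cite{WY} showed that the Maxwell field need not be small. For modified scattering we refer to \cite{B22}, \cite{MPB} and the references there.

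The Yang-Mills equations without particles have also been studied in depth. Eardley-Moncrief \cite{EM} proved global regularity for large data. Decay was obtained through conformal invariance by Christodoulou \cite{Chr}. See Taujanskas \cite{Tau} for large data and Wei-Yang-Yu \cite{WYY} for more recent developments.

Much less is known for the coupled non-abelian system. Choquet-Bruhat-Noutchegueme proved local existence in \cite{CBN91}, and Dossa-Nanga \cite{DN} solved the local characteristic problem. For massless particles the system is conformally invariant, which was used in \cite{CBN90} to construct small global solutions. For massive particles and non-abelian $G$ we know of no decay or scattering result, even for small compactly supported data.

The difficulty is that the problem is critical at timelike infinity. Massive particles create a current of size $t^{-3}$, hence a curvature of size $t^{-2}$ and a connection of size at best $t^{-1}$. The self-interaction $[A,F]$ therefore decays no faster than the current, and even a logarithmic loss in the density would make it dominant. At the same time the particles are deflected logarithmically from straight lines, by an amount which depends on their rotating colors. The goal of this paper is to determine the long time behavior in this situation, without assuming that the field is small.

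To state the result, denote the acceleration of a particle and the correction to its trajectory by
\begin{equation}\label{defC}
\cA(t,x,v,q)=\frac{\mathrm{Id}-\hat v\otimes\hat v}{v^0}\langle q,E+\hat v\times B\rangle,\qquad
\cC(t,v,q)=-\int_0^ts\,\cA(s,s\hat v,v,q)\,ds .
\end{equation}

\begin{thm}\label{thm:main}
There is an absolute constant $N$ with the following property. Let $M,R\ge1$ and let $(\mathring A,\mathring E,f_0)$ be admissible data such that $(v^0)^4f_0$ has bounded derivatives of all orders and
\begin{align*}
&\mathring A=0,\quad \mathring E=\mathfrak e\,x/|x|^3,\quad f_0=0\qquad\text{for }|x|\ge R,\text{ with some }\mathfrak e\in\g,\\
&\|\mathring A\|_{H^5}+\|\mathring E\|_{H^4}+\|(v^0)^4f_0\|_{W^{4,\infty}}\le M,\qquad 0\le f_0\le\vep\,(v^0)^{-N}.
\end{align*}
If $\vep$ is sufficiently small depending only on $M,R,G,\cO$, then the solution of \eqref{YMV} is smooth for all $t\ge0$ and has the following properties, with $C$ depending only on $M,R,G,\cO$.

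\emph{(i) Decay.} For all $t\ge0$ and $x\in\R^3$,
\begin{align*}
|F(t,x)|&\le C(1+t+|x|)^{-1}(1+|t-|x||)^{-1},\\
\iint f(t,x,v,q)\,dvdq&\le C\vep(1+t+|x|)^{-3}.
\end{align*}
For $|x|\le t+R$ we have more precisely
\begin{equation}\label{refined}
|F(t,x)|\le \frac{C}{1+t}\Big(\frac{1}{(1+|t-|x||)^{3}}+\frac{\vep}{1+|t-|x||}\Big).
\end{equation}

\emph{(ii) Modified scattering.} In the gauge $tA_0+x\cdot A=0$ there is a continuous function $f_\infty$ such that
\[
f\big(t,\,x+t\hat v+\cC(t,v,q),\,v,\,q\big)\longrightarrow f_\infty(x,v,q)\qquad\text{as }t\to\infty,
\]
uniformly and in $L^1$. Moreover $|\cC(t,v,q)|\le Cv^0(1+\vep\ln(1+t))$.
\end{thm}

Some comments are in order.

\begin{Remark}
The rate $t^{-3}$ is optimal whenever $f_0\ne0$, since the number of particles is conserved. The power $t^{-2}$ of the field is optimal whenever the final color density $\varrho(v)=\iint qf_\infty\,dxdq$ does not vanish identically. Indeed, suppose that $F=O(t^{-2-\gamma})$ in each cone $|x|\le\theta t$, $\theta<1$, for some $\gamma>0$. Then $A=O(t^{-1})$ there by \eqref{radial} below. Testing the Gauss law with $\phi(x/t)$, where $\phi\in C_c^\infty(\{|x|<1\})$, and letting $t\to\infty$ gives $\int\phi(\hat v)\varrho(v)dv=0$.
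\end{Remark}

\begin{Remark}
Any $\mathring A$ and $f_0$ supported in $\{|x|\le R/2\}$ can be completed to admissible data which are Coulomb for $|x|\ge R$. Solve the coercive equation $D_iD_i\phi=J^0$. For $|x|>R/2$ we have $D\phi=\mathfrak e\,x/|x|^3+\mathrm{curl}\,W$ for some $\mathfrak e$ and $W$. Then take $\mathring E=D\phi-\mathrm{curl}(\zeta W)$, where $\zeta=0$ for $|x|\le 3R/4$ and $\zeta=1$ for $|x|\ge R$.
\end{Remark}

\begin{Remark}
The momenta may be unbounded, so Gaussian and polynomial tails are allowed. In contrast with the abelian result of \cite{WY}, we do not treat spatial tails other than the Coulomb field, and we make no attempt to optimize $N$. We also do not claim that $\cC/\ln t$ has a limit.
\end{Remark}

Our treatment of the particles rests on the idea of Wei-Yang \cite{WY}, who built on \cite{Sch}. The initial distribution is decomposed dyadically. For the piece with momenta of size $2^k$, one compares two characteristics arriving at the same point and finds that the momentum support has diameter $O(2^{ck}/t)$. This gives the density without a logarithm and for large fields, and the polynomial loss in $2^k$ is summable. For YMV particles of different colors are deflected differently, so the comparison cannot be made between arbitrary characteristics. We observe that it holds \emph{for each fixed final color}. The two colors at earlier times then differ by the holonomy of a thin strip, which is $O(t^{-1}\ln t)$.

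For the field there is no linear representation formula to rely on. We apply a conformal inversion as in the massless theory \cite{Chr}, \cite{WYY}, although the matter is not conformally invariant. Timelike infinity becomes a point, and the current becomes a small source with a scale invariant singularity at that point. We show that the light cone argument of Eardley-Moncrief \cite{EM} tolerates such a source, however large the regular part of the field is. Derivatives of the current are removed by the method of Glassey-Strauss \cite{GS86}, in a form close to the division lemma of Bouchut-Golse-Pallard \cite{BGP}. As in \cite{GS86}, derivatives of $f$ enter only through a logarithm. This is essential here, because our bound for them is exponential in a power of $2^k$. The use of a correction $\cC$ built from the solution itself is inspired by Bigorgne \cite{B26}.

Section 2 contains the local theory, the inversion and the bootstrap assumption. The characteristics are studied in Section 3 and the dyadic pieces of $f$ in Section 4. Section 5 gives the estimates for the Yang-Mills field, and Section 6 completes the proof of Theorem \ref{thm:main}.

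\section{Local solutions and the conformal inversion}

The distribution $f$ is constant along the characteristics
\begin{equation}\label{cha}
X'=\hat V,\qquad V'=\langle Q,E+\hat V\times B\rangle,\qquad D_tQ:=Q'+[A_0+\hat V\cdot A,Q]=0 .
\end{equation}
Their flow preserves $dxdvdq$, and $\hat V'=\cA(t,X,V,Q)$. Integrating the Vlasov equation against $q$ gives $D_\mu J^\mu=0$.

Norms of tensors are the Euclidean norms of their components, so $|F|$ and $|DF|$ are gauge invariant. On a convex set containing a point $z$, parallel transport along the rays from $z$ defines the radial (Cronstr\"om) gauge $\xi^\mu A_\mu(z+\xi)=0$. In this gauge
\begin{equation}\label{radial}
A_\mu(z+\xi)=\int_0^1\theta\,\xi^\nu F_{\nu\mu}(z+\theta\xi)\,d\theta .
\end{equation}

We use the standard local theory (compare \cite{CBN91}) in the following form.

\begin{Prop}\label{prop:local}
The data of Theorem \ref{thm:main} have a unique maximal smooth solution on an interval $[0,T_*)$ in the gauge $A_0=0$. All derivatives of $A$ and of $(v^0)^4f$ are bounded on compact time intervals. Moreover:
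\begin{enumerate}
\item[(a)] there is $T_0=T_0(M,R)\in(0,1]$ such that $T_*>T_0$ and $|F|+|DF|+|D^2F|\le C(M,R)$ for $t\le T_0$;
\item[(b)] for $|x|\ge R+t$ we have $f=0$, $E=\mathfrak e\,x/|x|^3$, $B=0$ and $A=-tE$;
\item[(c)] if $T_*<\infty$, then $|F|+|DF|$ is unbounded on $[0,T_*)\times\R^3$.
\end{enumerate}
\end{Prop}
\begin{proof}
The unknown $U=(A,E,B)$ solves the semilinear symmetric hyperbolic system
\[
\pa_tA=-E,\qquad \pa_tE=D\times B-J,\qquad \pa_tB=-D\times E .
\]
By \eqref{cha}, a bound for $\|U\|_{W^{m,\infty}}$ on a finite time interval gives a bound for $\|(v^0)^4f\|_{W^{m,\infty}}$, for each $m\ge1$. Set $\mathcal E_m=\|U\|_{H^m}+\|(v^0)^2f\|_{H^m}$, which controls $\|J\|_{H^m}$. Apply the Moser product and commutator estimates, for $f$ on unit cubes in $v$, and sum over the cubes using $(v^0)^{-2}\in L^2$. This yields
\[
\frac{d}{dt}\mathcal E_m\le C_m\big(1+\|U\|_{W^{1,\infty}}+\|(v^0)^4f\|_{W^{1,\infty}}\big)\mathcal E_m .
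\]
Hence the usual iteration is bounded in $\mathcal E_4$ and contracts in $\mathcal E_0$ for a time depending only on $M,R$, and the solution stays smooth as long as $\|U\|_{W^{1,\infty}}$ is bounded. The Gauss law and the relation between $B$ and $A$ are propagated, since their defects have zero time derivative.

Now (a) follows from $H^4\subset W^{2,\infty}$ and the equations, and (b) from the finite speed of propagation. If $F$ and $DF$ are bounded on a finite interval, then so are successively $A$, $\pa F$ and $\pa A$. This gives (c).
\end{proof}

From now on we translate time so that \emph{the initial time is}
\[
t_0=2(R+1)^2/T_0\ge8,
\]
and we translate $T_*$ accordingly. For finite $T\in(t_0,T_*]$ let
\[
\cU_T=\{t_0\le t<T,\ t-|x|\ge t_0/2\}.
\]
This set contains the region $|x|\le R+t-t_0$, $t<T$, outside of which the solution is explicit. For $\mathbf x=(t,x)$ with $t>|x|$ define
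\[
\tau^2=t^2-|x|^2,\qquad y=I(\mathbf x)=-\frac{\mathbf x}{\tau^2},\qquad \si=-y^0=\frac t{\tau^2},\qquad \Gamma=\frac{t+|x|}{t-|x|}.
\]
The inversion $I$ maps the forward light cone onto the backward one, and sends timelike infinity to $y=0$. Note that
\begin{equation}\label{sigma}
\frac1{2(t-|x|)}\le\si\le\frac1{t-|x|},\qquad 1\le\si t\le\Gamma .
\end{equation}
In particular $\si\le1/4$ on $\cU_T$. We have $dI=\tau^{-2}L$, where
\[
Lp=-p-2\tau^{-2}\eta(\mathbf x,p)\,\mathbf x
\]
is a Lorentz transformation preserving the time orientation. Its singular values are $\Gamma,1,1,\Gamma^{-1}$.

Define $\tilde A,\tilde F$ by $A=I^*\tilde A$ and $F=I^*\tilde F$. Derivatives of these are always taken in $y$. By the conformal invariance of the Yang-Mills operator,
\begin{equation}\label{YMinv}
D^\nu\tilde F_{\mu\nu}=\tilde J_\mu,\qquad \tilde J=\tau^6LJ .
\end{equation}
A two-form is multiplied at most by the product of the two largest singular values, so
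\begin{equation}\label{FFt}
|F|\le\tau^{-4}\Gamma|\tilde F|=(t-|x|)^{-3}(t+|x|)^{-1}|\tilde F| .
\end{equation}

\begin{Lem}\label{lem:layer}
Let $\si_0=1/t_0$ and $\si_1=1/(t_0+T_0/2)$. There is $C_0=C_0(M,R)$ such that
\[
|\tilde F|+|D\tilde F|+|D^2\tilde F|\le C_0\qquad\text{on }I(\cU_T)\cap\{\si\ge\si_1\}.
\]
If $z\in I(\cU_T)$, then the part of the solid backward light cone of $z$ on which $\si\le\si_0$ lies in $I(\cU_T)$.
\end{Lem}
\begin{proof}
The function $\si$ decreases in $t$, and $\si=1/(2b)$ on the hyperboloid $t=b+\sqrt{b^2+|x|^2}$. Hence $\si\ge\si_1$ implies
\[
t-t_0\le T_0/2+\varphi(|x|),\qquad \varphi(r)=\sqrt{t_0^2/4+r^2}-t_0/2 .
\]
We have $\varphi(R+1)\le(R+1)^2/t_0=T_0/2$ and $0\le\varphi'<1$. If $|x|\le R+1$, then $t\le t_0+T_0$ and Proposition \ref{prop:local}(a) applies.

If $|x|\ge R+1$, then $|x|\ge R+t-t_0$ and the field is Coulomb. Writing $y=(y^0,y')$, we find $\tilde F=\pm\mathfrak e|y'|^{-2}d|y'|\wedge dy^0$, and all commutators vanish. As $|y'|=\si|x|/t\ge\si_1/(1+t_0)$, the bound follows.

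For the last claim, $\si\le\si_0$ implies $t\ge t_0$ and $t-|x|\ge t_0/2$. Also $t<T$ in the past of $z$, because $I$ preserves the causal order.
\end{proof}

Fix $\al=1/8$. In Sections 3 to 5 we work under the bootstrap assumption
\begin{equation}\label{boot}
\|F\|_T:=\sup_{I(\cU_T)}\big(\si^2|\tilde F|+\si^{3+\al}|D\tilde F|\big)\le\Lambda .
\end{equation}
The constants implied by $\les$ may depend on $M,R,G,\cO,N$ and $\Lambda$. They do not depend on $T$, $\vep$ or the dyadic parameter $P$ below. The letter $c$ denotes absolute exponents, which may change from line to line and do not depend on $N$. The number $N$ is chosen larger than each of the finitely many exponents $c+1$ that occur.

Since $|\pa^jI|\les\Gamma^ct^{-1-j}$ for $j=1,2$, we obtain from \eqref{sigma}, \eqref{FFt} and \eqref{boot} that
\begin{equation}\label{phys}
|F|\les(t-|x|)^{-1}(t+|x|)^{-1},\qquad |DF|\les\Gamma^ct^{-3+\al}\qquad\text{on }\cU_T .
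\end{equation}

\section{Bounds on the colored characteristics}

For $P\ge1$, we say that a characteristic has \emph{size $P$} if $|X(t_0)|\le R$ and $|V(t_0)|\le2P$. The first lemma does not see the color, and follows \cite[Section 2]{WY}.

\begin{Lem}\label{lem:V}
There is a constant $C_*\les1$ such that every characteristic of size $P$ satisfies $V^0\le C_*P$ and stays in the convex set
\[
\cK_P=\big\{t_0\le t<T,\quad |x|\le R+t-t_0,\quad |x|\le\big(1-\tfrac1{2C_*^2P^2}\big)t\big\}\subset\cU_T.
\]
On $\cK_P$ we have
\begin{equation}\label{onK}
\Gamma\les P^2,\qquad |F|\les P^2t^{-2},\qquad |DF|\les P^ct^{-3+\al}.
\end{equation}
Moreover $W=X-t\hat V$ satisfies $|W(t)|\les P^2\ln t$.
\end{Lem}
\begin{proof}
Let $U$ be the maximum of $V^0$ on $[t_0,t]$. There $|\hat V|\le1-1/(2U^2)$, and hence
\[
s-|X(s)|\ge \frac{t_0}2+\frac{s-t_0}{2U^2}\ge\max\Big\{1,\frac s{2U^2}\Big\}.
\]
By \eqref{phys},
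\[
U-V^0(t_0)\les\int_1^\infty\frac{ds}{s\max\{1,s/(2U^2)\}}=1+\ln(2U^2).
\]
Thus $U\le C_*P$ and the characteristic stays in $\cK_P$. Estimate \eqref{onK} follows from \eqref{phys}. Finally $|W'|=t|\cA|\les P^2/t$.
\end{proof}

To compare colors we use the following fact. If $\Sigma(s,\theta)$ is a parametrized surface and $\phi(s,\theta)$ is $\g$-valued, then
\begin{equation}\label{holo}
(D_sD_\theta-D_\theta D_s)\phi=[F(\pa_s\Sigma,\pa_\theta\Sigma),\phi].
\end{equation}
Recall also that a derivative of $|\phi|$ is bounded by the norm of the corresponding covariant derivative of $\phi$. The next lemma removes the logarithm.

\begin{Lem}\label{lem:two}
Let $(X_i,V_i,Q_i)$, $i=1,2$, be characteristics of size $P$. If $X_1(t)=X_2(t)$ and $Q_1(t)=Q_2(t)$ at some time $t<T$, then
\[
|V_1(t)-V_2(t)|\les P^c\,t^{-1}.
\]
\end{Lem}
\begin{proof}
Let $Z=X_1-X_2$. Then $Z-sZ'=W_1-W_2$, that is, $(Z/s)'=-(W_1-W_2)/s^2$. Integrating from $s$ to $t$, where $Z$ vanishes, and using Lemma \ref{lem:V}, we get
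\begin{equation}\label{rough}
|Z(s)|+s|Z'(s)|\les P^2\ln s,\qquad t_0\le s\le t .
\end{equation}
Also $|V_1-V_2|\les P^3|Z'|$, because $V_i^0\les P$.

Consider the strip $\Sigma(s,\theta)=(s,X_2(s)+\theta Z(s))$, $0\le\theta\le1$, which lies in $\cK_P$. Define $\phi$ by $\phi(s,0)=Q_2(s)$ and $D_\theta\phi=0$. Since $D_s\phi=0$ at $\theta=0$, identity \eqref{holo} gives
\[
|D_s\phi(s,1)|\les P^2s^{-2}|Z(s)|\les P^4s^{-2}\ln s .
\]
Now $\phi(t,1)=Q_2(t)=Q_1(t)$, and $D_sQ_1=0$ along $\Sigma(s,1)$. Therefore
\[
|\phi(s,1)-Q_1(s)|\les P^4s^{-1}\ln s .
\]
On the other hand $\pa_\theta\langle\phi,F_{\mu\nu}(\Sigma)\rangle=\langle\phi,Z^iD_iF_{\mu\nu}\rangle$. With \eqref{onK} and \eqref{rough}, these two facts show that
\[
\big|\langle Q_1,F(s,X_1)\rangle-\langle Q_2,F(s,X_2)\rangle\big|\les P^cs^{-3+\al}\ln s .
\]
The acceleration $\cA$ is linear in $\langle q,F\rangle$, with coefficients that are bounded and Lipschitz in $v$. Hence
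\[
|Z''|\les P^cs^{-3+\al}\ln s+P^2s^{-2}|V_1-V_2|\les P^cs^{-3+\al}\ln s .
\]
So $(W_1-W_2)'=-sZ''$ is integrable, and $t|Z'(t)|=|W_1(t)-W_2(t)|\les P^c$.
\end{proof}

We also need a bound for the linearized flow. For a family of characteristics with parameter $\theta$, write
\[
\delta X=\pa_\theta X,\quad \delta V=\pa_\theta V,\quad \delta W=\pa_\theta W,\quad \delta Q=D_\theta Q=\pa_\theta Q+[\delta X\cdot A,Q].
\]

\begin{Lem}\label{lem:var}
Along a characteristic of size $P$, the quantity $\mathcal N(s)=|\delta V|+s^{-\al}|\delta Q|+s^{-2\al}|\delta W|$ satisfies
\[
\mathcal N(t_0)\le e^{CP^c}\,t^{2\al}\mathcal N(t)\qquad\text{with }C\les1 .
\]
\end{Lem}
\begin{proof}
We have $|\delta X|\le|\delta W|+s|\delta V|\les s\mathcal N$. By \eqref{holo} and \eqref{onK}, $|D_s\delta Q|\les P^2s^{-1}\mathcal N$. Differentiating \eqref{cha} and $W'=-s\cA$ in $\theta$, we get
\[
|\delta V'|+s^{-1}|\delta W'|\les|DF||\delta X|+|F|(|\delta V|+|\delta Q|)\les P^cs^{-2+\al}\mathcal N .
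\]
Hence $|\mathcal N'|\le(2\al s^{-1}+CP^cs^{-1-\al})\mathcal N$, and Gronwall's inequality applies.
\end{proof}

\section{Dyadic pieces of the density distribution}

Let $\psi$ be smooth, even and nonincreasing on $[0,\infty)$, with $\psi=1$ on $[-1,1]$ and support in $[-2,2]$. Let $f_k$ solve the Vlasov equation in the given field, with initial data
\[
\psi(|v|)f_0\quad(k=1),\qquad \big(\psi(2^{1-k}|v|)-\psi(2^{2-k}|v|)\big)f_0\quad(k\ge2).
\]
Whenever $f_k$ is under consideration we put $P=2^k$. Then $0\le f_k\les\vep P^{-N}$, and the support of $f_k$ consists of characteristics of size $P$.

Let $J_k$ be the current of $f_k$. On a compact time interval the flow has bounded derivatives. Thus $\sum_{k>K}f_k$ and its derivatives are $O((v^0)^{-4})$ uniformly in $K$, and they vanish on any given ball in $v$ once $K$ is large. It follows that $\sum J_k$ converges to $J$ locally in $C^2$.

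\begin{Prop}\label{prop:density}
For $t_0\le t<T$,
\[
\iint f_k(t,x,v,q)\,dvdq\les\vep P^{c-N}t^{-3}.
\]
In any gauge, the derivative of $f_k(t,\cdot)$ in the direction $(\dot x,\dot v,\dot q)$ is bounded by
\begin{equation}\label{df}
e^{CP^c}\big(|\dot x-t(\dot v\cdot\nabla_v)\hat v|+t^{2\al}|\dot v|+t^\al|\dot q+[\dot x\cdot A,q]|\big),\qquad C\les1 .
\end{equation}
\end{Prop}
\begin{proof}
Fix $(t,x,q)$. By Lemma \ref{lem:two}, the support of $f_k(t,x,\cdot,q)$ has diameter $\les P^c/t$. Integrating first in $v$ and then in $q$ gives the first bound. For the second, $f_k$ is constant along characteristics, so its derivative along a family of them is $\les\mathcal N(t_0)$. Now use Lemma \ref{lem:var}, noting that $\mathcal N$ is gauge invariant.
\end{proof}

Next we describe $f_k$ in the inverted coordinates. Define the new momentum $w\in\R^3$ and the new density by
\[
(w^0,w)=L(v^0,v),\qquad \hat w^\mu=w^\mu/w^0,\qquad g_k(y,w,q)=\tau^6f_k(t,x,v,q).
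\]
Since $dv/v^0=dw/w^0$, formula \eqref{YMinv} becomes
\begin{equation}\label{Jk}
\tilde J^\mu_k=\iint q\,\hat w^\mu g_k\,dwdq .
\end{equation}

\begin{Lem}\label{lem:g}
Let
\[
\cT=\hat w^\mu\pa_{y^\mu}+b\cdot\nabla_w-[\hat w^\mu\tilde A_\mu,q]\cdot\nabla_q,\qquad
b_i=\tau^{-2}\langle q,\tilde F_{i\nu}\rangle\hat w^\nu-2\tau^2\Big(\frac{y_i}{w^0}+w_i\,\eta(\hat w,y)\Big).
\]
Then for every smooth $\phi(y,w,q)$ whose support in $y$ is a compact subset of the interior of $I(\cU_T)$,
\begin{equation}\label{weak}
\iiint(\cT\phi)\,g_k\,dydwdq=0 .
\end{equation}
On the support of $g_k$ we have
\begin{equation}\label{bbound}
w^0\les P^3,\qquad |b|+|\nabla_{w,q}b|\les P^c\si^{-1},\qquad |\pa_yb|\les P^c(\si^{-2}+\si^2|\pa\tilde F|).
\end{equation}
Finally, with $C\les1$,
\begin{equation}\label{gbound}
\iint g_k\,dwdq\les\vep P^{c-N}\si^{-3},\qquad \iint|\pa_yg_k|\,dwdq\le e^{CP^c}\si^{-c}(1+|\tilde A|).
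\end{equation}
\end{Lem}
\begin{proof}
Let $s$ be the proper time of a characteristic and $n=L(V^0,V)$. Differentiating the formula for $L$ and using \eqref{cha}, we find
\[
\frac{dy}{ds}=\tau^{-2}n,\qquad \frac{dn_\mu}{ds}=\tau^{-4}\langle Q,\tilde F_{\mu\nu}\rangle n^\nu-2y_\mu-2\eta(y,n)n_\mu .
\]
Hence $d/ds=\tau^{-2}w^0\cT$. The Vlasov equation states that $\int f_k\,(d\phi/ds)\,d\mathbf x\,\frac{dv}{v^0}\,dq=0$. As $d\mathbf x=\tau^8dy$, this is \eqref{weak}.

On the support of $g_k$ we have $\Gamma\les P^2$. Therefore $w^0\les P^3$ and $\si^{-1}\le\tau\le t\les P^2\si^{-1}$. Together with $|y|\les\si$, $\tau^{-2}=-\eta(y,y)$ and \eqref{boot}, this gives \eqref{bbound}.

The first bound in \eqref{gbound} follows from Proposition \ref{prop:density}, since $dw\les\Gamma\,dv$ and $\tau^6t^{-3}=\si^{-3}$. The second follows from \eqref{df} and the chain rule, with $\pa_tf_k$ expressed through the Vlasov equation.
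\end{proof}

\section{Bound for the Yang-Mills field}

In this section we work only in the coordinates $y$ and drop the tildes. Fix a smooth function $\chi$ of $\si$ with values in $[0,1]$, equal to $1$ for $\si\le\si_1$ and to $0$ for $\si\ge(\si_0+\si_1)/2$.

Fix $z\in I(\cU_T)$ with $\si(z)\le\si_1$. In estimates at $z$ or on its backward cone, $\si$ stands for $\si(z)$. Write $\xi=y-z$. The backward cone of $z$ consists of the points
\[
y=z+r\ell,\qquad \ell=(-1,\omega),\quad\omega\in\mathbb S^2,\quad 0\le r\le\si_0-\si,
\]
at which $\si(y)=\si+r$. For $h$ vanishing near and below the base $\{y^0=-\si_0\}$, set
\[
\cG[h]=\frac1{4\pi}\int_{\mathbb S^2}\int_0^{\si_0-\si}h(z+r\ell)\,r\,drd\omega=\frac1{2\pi}\int_{\xi^0<0}\delta(\eta(\xi,\xi))\,h\,dy .
\]
Kirchhoff's formula reads $h(z)=-\cG[\pa^\mu\pa_\mu h]$.

We use the radial gauge centered at $z$, which is available by Lemma \ref{lem:layer}. By \eqref{radial} and \eqref{boot}, on the cone
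\begin{equation}\label{Acrude}
\begin{split}
|A|&\les\frac1r\int_0^r\frac{s\,ds}{(\si+s)^2}\les\si^{-1},\\
|\pa A|&\les\si^{-2}+\frac1{r^2}\int_0^rs^2(|DF|+|A||F|)(z+s\ell)\,ds\les\si^{-2-\al}.
\end{split}
\end{equation}

We begin with the contribution of the particles. Let
\[
a_\mu(\xi,w)=\xi_\mu/\eta(\hat w,\xi).
\]
On the cone $\eta(\hat w,\xi)\ge r/(2(w^0)^2)$. So on the cone, and on the support of $g_k$,
\begin{equation}\label{abound}
|\pa_\xi^i\nabla_w^ja_\mu|\les P^cr^{-i},\qquad i+j\le2 .
\end{equation}

\begin{Lem}\label{lem:div}
Let $\Theta(y,w,q)$ be smooth near the cone and vanish near and below its base. Then in any gauge
\begin{equation}\label{div}
\cG\Big[\pa_\mu\iint\Theta g_k\,dwdq\Big]=\cG\Big[\iint\cT(a_\mu\Theta)\,g_k\,dwdq\Big].
\end{equation}
\end{Lem}
\begin{proof}
Suppose first that $\Theta$ vanishes near $y=z$. For any smooth function $\phi$ of $\eta(\xi,\xi)$ we have $\pa_\mu\phi=a_\mu\cT\phi$. If $\phi$ is supported close enough to the cone, then \eqref{weak} gives, on $\{\xi^0<0\}$,
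\[
\iiint\phi\,\pa_\mu(\Theta g_k)=-\iiint a_\mu\Theta\,(\cT\phi)\,g_k=\iiint\phi\,\cT(a_\mu\Theta)\,g_k .
\]
Letting $\phi$ tend to the Dirac mass proves \eqref{div}. In general we apply this to $(1-\psi(\xi^0/d))\Theta$. The errors on both sides are $O(d)$, and we let $d\to0$.
\end{proof}

\begin{Prop}\label{prop:matter}
There is a number $\kappa\les\vep$, independent of $z$ and $T$, such that $|J(y)|\le\kappa\,\si(y)^{-3}$ on $I(\cU_T)$ and
\[
|\cG[D_\mu(\chi J_\nu)]|\le\kappa\si^{-2},\qquad |\cG[D_\lambda D_\mu(\chi J_\nu)]|\le(1+\kappa)\si^{-3-\al}.
\]
\end{Prop}
\begin{proof}
The bound for $J$ follows from \eqref{Jk} and \eqref{gbound} by summing over $k$. Now fix $k$ and write
\[
H=\chi J_{k,\nu}=\iint\Theta g_k\,dwdq,\qquad \Theta=\chi\hat w_\nu q .
\]
We abbreviate $\vep P^{c-N}$ to $\vep_k$, where $c$ may still change. By \eqref{gbound}, for $0<d\le\si$,
\begin{equation}\label{basic}
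\begin{split}
\cG\Big[r^{-j}\iint g_k\Big]&\les\vep_k\si^{-1-j}\qquad(j=0,1),\\
\cG\Big[\mathbf 1_{r\ge d}\,r^{-2}\iint g_k\Big]&\les\vep_k\si^{-3}\big(1+\ln(\si/d)\big).
\end{split}
\end{equation}
By \eqref{bbound} and \eqref{Acrude}, the following holds on the cone and on the support of $g_k$. The coefficients of $\nabla_w$ and $\nabla_q$ in $\cT$, as well as their derivatives in $(w,q)$, are $\les P^c\si^{-1}$. Their derivatives in $y$ are $\les P^c\si^{-2-\al}$.

\emph{One derivative.} We have $|\cT(a_\mu\Theta)|+|[A_\mu,\Theta]|\les P^c(r^{-1}+\si^{-1})$. So \eqref{div} and \eqref{basic} give $|\cG[D_\mu H]|\les\vep_k\si^{-2}$, which is summable in $k$.

\emph{Two derivatives, lower order terms.} We expand
\[
D_\lambda D_\mu H=\pa_\lambda\pa_\mu H+\pa_\lambda[A_\mu,H]+\pa_\mu[A_\lambda,H]-[\pa_\mu A_\lambda,H]+[A_\lambda,[A_\mu,H]] .
\]
For the second and third terms we use \eqref{div} with the amplitude $[A,\Theta]$, for which
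\[
|\cT(a[A,\Theta])|\les P^c(r^{-1}\si^{-1}+\si^{-2-\al}).
\]
For the last two we use \eqref{Acrude} directly. By \eqref{basic}, these four terms contribute $\les\vep_k\si^{-3-\al}$.

\emph{Two derivatives, main term.} Let $d\in(0,\si]$ be chosen below. Split $\Theta=\Theta_1+\Theta_2$ with $\Theta_1=\psi(\xi^0/d)\Theta$, and accordingly $H=H_1+H_2$. We differentiate \eqref{div} with respect to the vertex, keeping the gauge and the function $\Theta_i$ fixed. This gives
\begin{equation}\label{div2}
\cG[\pa_\lambda\pa_\mu H_i]=\cG\Big[\iint\pa'_\lambda\big(\cT(a_\mu\Theta_i)g_k\big)\,dwdq\Big],
\end{equation}
where $\pa'_\lambda$ is the derivative in $y^\lambda$ which does not act on the argument $\xi$ of $a_\mu$ and its derivatives.

As $\Theta_2$ vanishes near $z$, we may write $\pa'_\lambda$ as the full derivative minus its action on $a_\mu$, and apply \eqref{div} once more:
\[
\cG[\pa_\lambda\pa_\mu H_2]=\cG\Big[\iint\Big(\cT\big(a_\lambda\cT(a_\mu\Theta_2)\big)-\cT(\Theta_2\,\pa_\lambda a_\mu)\Big)g_k\,dwdq\Big].
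\]
The factor in front of $g_k$ vanishes for $r<d$. By \eqref{abound} it is $\les P^c(r^{-2}+\si^{-2-\al})$. Thus
\[
|\cG[\pa_\lambda\pa_\mu H_2]|\les\vep_k\big(\si^{-3}\ln(\si/d)+\si^{-3-\al}\big).
\]
For $i=1$ the integrand in \eqref{div2} is supported in $r\le2d\le2\si$, where it is
\[
\les P^c\big(r^{-1}|\pa_yg_k|+(r^{-1}d^{-1}+\si^{-2-\al})g_k\big).
\]
By \eqref{gbound} and \eqref{Acrude} we obtain, with some $C\les1$ and $c\ge1$,
\[
|\cG[\pa_\lambda\pa_\mu H_1]|\le d\,e^{CP^c}\si^{-c}+C\vep_k\si^{-3-\al}.
\]
With these $C$ and $c$ we take $d=2^{-k}e^{-CP^c}\si^c$. Then $\ln(\si/d)\les P^c\si^{-\al}$, so the exponential factor costs only a power of $P$. Altogether
\[
|\cG[D_\lambda D_\mu H]|\le2^{-k}+C\vep P^{c-N}\si^{-3-\al},
\]
and summing over $k\ge1$ finishes the proof.
\end{proof}

In the rest of this section we assume $\kappa\le1$, and \emph{the constants $C$ do not depend on $\Lambda$}. The bootstrap assumption will enter the estimates only through Proposition \ref{prop:matter}.

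Complete $\ell$ to a null frame by $\underline\ell=(-1,-\omega)$ and orthonormal spatial vectors $e_1,e_2$ perpendicular to $\omega$. Let $|F|_\ell$ be the norm of all components of $F$ in this frame except $F(\underline\ell,e_1)$ and $F(\underline\ell,e_2)$. Put
\[
\mathcal F(\omega)=\int_0^{\si_0-\si}r^2|F|_\ell^2(z+r\ell)\,dr .
\]
The following is the argument of Eardley-Moncrief \cite{EM} in the presence of a singular current.

\begin{Lem}\label{lem:EM}
We have $\int_{\mathbb S^2}\mathcal F\,d\omega\le C(1+\kappa/\si)$. If $\Psi$ is smooth, $\g$-valued and vanishes near and below the base of the cone, then
\begin{equation}\label{EM}
|\Psi(z)|\le|\cG[D^\mu D_\mu\Psi]|+C\Big(1+\frac\kappa\si\Big)\int_0^{\si_0-\si}\sup_\omega|\Psi(z+r\ell)|\,dr .
\end{equation}
\end{Lem}
\begin{proof}
The section $S_s$ of the solid cone at $y^0=-s$ is a ball of radius less than $s$. Hence $\|J\|_{L^2(S_s)}\le C\kappa s^{-3/2}$. The energy identity and Lemma \ref{lem:layer} give $\|F\|_{L^2(S_s)}\le C(1+\kappa s^{-1/2})$. The density of the energy flux through the cone is comparable to $|F|_\ell^2$. So the same identity yields
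\[
\int_{\mathbb S^2}\mathcal F\,d\omega\le C+C\int_\si^{\si_0}\kappa s^{-3/2}(1+\kappa s^{-1/2})\,ds\le C(1+\kappa/\si).
\]

Next we expand
\[
D^\mu D_\mu\Psi=\pa^\mu\pa_\mu\Psi+2\pa^\mu[A_\mu,\Psi]-[\pa^\mu A_\mu,\Psi]+[A^\mu,[A_\mu,\Psi]] .
\]
The gradient of a function of $\eta(\xi,\xi)$ is proportional to $\xi$, and $\xi^\mu A_\mu=0$. Approximating as in Lemma \ref{lem:div}, we see that $\cG[\pa^\mu[A_\mu,\Psi]]=0$. Therefore
\begin{equation}\label{EM1}
|\Psi(z)|\le|\cG[D^\mu D_\mu\Psi]|+C\,\cG\big[(|A|^2+|\pa^\mu A_\mu|)|\Psi|\big].
\end{equation}
By \eqref{radial} and the Yang-Mills equations, at the point $z+r\ell$ we have
\[
A_\mu=\frac1r\int_0^rs\,\ell^\nu F_{\nu\mu}\,ds,\qquad
\pa^\mu A_\mu=\frac1{r^2}\int_0^rs^2\ell^\nu\big(J_\nu-[A^\mu,F_{\nu\mu}]\big)\,ds,
\]
with the integrands evaluated at $z+s\ell$. Note that $|\ell^\nu F_{\nu\mu}|\le C|F|_\ell$. The Cauchy-Schwarz inequality gives first $r|A|^2\le C\mathcal F(\omega)$, and then
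\[
r|\pa^\mu A_\mu|\le\frac Cr\int_0^r\frac{\kappa s^2\,ds}{(\si+s)^3}+\frac{C\mathcal F(\omega)^{1/2}}r\int_0^rs^{3/2}|F|_\ell\,ds\le C\Big(\frac\kappa\si+\mathcal F(\omega)\Big).
\]
Inserting these bounds in \eqref{EM1} proves \eqref{EM}.
\end{proof}

We can now improve the bootstrap assumption.

\begin{Prop}\label{prop:field}
There are $\kappa_0>0$ and $C_1$, depending only on $M,R,G,\cO$, such that if $\kappa\le\kappa_0$, then
\[
|F|\le C_1(1+\kappa\si^{-2}),\qquad |DF|\le C_1\si^{-3-\al}\qquad\text{on }I(\cU_T).
\]
\end{Prop}
\begin{proof}
At points with $\si\ge\si_1$ we have Lemma \ref{lem:layer}. So let $z$ be as above. The Bianchi identity and \eqref{YMinv} give
\begin{equation}\label{waveF}
D^\lambda D_\lambda F_{\mu\nu}=D_\nu J_\mu-D_\mu J_\nu+2[F^\lambda{}_\mu,F_{\lambda\nu}] .
\end{equation}
In the null frame the bracket contains no product of two components $F(\underline\ell,e_i)$. Such a product could occur only in its $(\underline\ell,\underline\ell)$ component, which vanishes by antisymmetry. Hence the bracket is bounded by $C|F|_\ell|F|$.

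For a constant $\beta\ge1$ to be chosen, let
\[
h_0(s)=e^{\beta(\si_0-s)}(1+\kappa s^{-2}),\qquad S_0=\sup\frac{|F(y)|}{h_0(\si(y))},
\]
where the supremum is over $I(\cU_T)\cap\{\si\le\si_0\}$. It is finite by \eqref{boot}, as $\si\ge1/T$.

Apply \eqref{EM} to $\Psi=\chi F_{\mu\nu}$. All terms in which a derivative falls on $\chi$ are bounded by Lemma \ref{lem:layer}. For the current we use Proposition \ref{prop:matter}. For the bracket we use the Cauchy-Schwarz inequality and the bound for $\int\mathcal F\,d\omega$. The result is
\[
|F(z)|\le C(1+\kappa\si^{-2})+CS_0\big(\mathcal I_1+\mathcal I_2^{1/2}\big),\qquad
\mathcal I_p=\Big(1+\frac\kappa\si\Big)\int_\si^{\si_0}h_0(s)^p\,ds .
\]
For $p=1,2$ the last integral is at most $\beta^{-1}h_0(\si)^p$, and also at most $Ce^{p\beta(\si_0-\si)}(1+\kappa^p\si^{1-2p})$. Since $\kappa/\si\le\kappa^{1/2}(1+\kappa\si^{-2})$, we conclude that
\[
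\mathcal I_p\le C(\beta^{-1}+\kappa^{1/2})\,h_0(\si)^p .
\]
Thus $S_0\le C+C(\beta^{-1/2}+\kappa^{1/4})S_0$, with $C$ independent of $\beta$. Taking $\beta$ large and $\kappa_0$ small proves the first estimate.

For the second estimate we commute \eqref{waveF} with $D_\lambda$, using
\[
D^\rho D_\rho D_\lambda\Psi=D_\lambda D^\rho D_\rho\Psi+2[F^\rho{}_\lambda,D_\rho\Psi]-[J_\lambda,\Psi].
\]
Lemma \ref{lem:layer} bounds $J$ and $DJ$ where $\chi$ is not constant. So on the cone
\[
\big|D^\rho D_\rho(\chi D_\lambda F_{\mu\nu})-D_\lambda D_\nu(\chi J_\mu)+D_\lambda D_\mu(\chi J_\nu)\big|\le C\big(1+|F||DF|+|J||F|\big).
\]
By the first estimate, $r|F(z+r\ell)|\le C(1+\kappa/\si)$ and $\cG[|J||F|]\le C\si^{-3}$. Let
\[
h_1(s)=e^{\beta'(\si_0-s)}s^{-3-\al},
\]
and let $S_1$ be the supremum of $|DF|/h_1$ over the same set as before. Then \eqref{EM} and Proposition \ref{prop:matter} give
\[
|DF(z)|\le C\si^{-3-\al}+CS_1\Big(1+\frac\kappa\si\Big)\int_\si^{\si_0}h_1(s)\,ds .
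\]
The integral is at most $\min\{1/\beta',\si\}\,h_1(\si)$. Hence $S_1\le C+C(1/\beta'+\kappa)S_1$. It remains to take $\beta'$ large and to decrease $\kappa_0$ if necessary.
\end{proof}

\section{Proof of the main theorem}

We return to the original coordinates, still with initial time $t_0$.

\medskip
\noindent\emph{Decay.} We may assume $C_1\ge C_0$. Set $\Lambda=4C_1$, and then take $\vep$ so small that $\kappa\le\kappa_0$. By Lemma \ref{lem:layer}, assumption \eqref{boot} holds for $T$ close to $t_0$. Whenever it holds, Proposition \ref{prop:field} gives $\|F\|_T\le3C_1$. For $T<T_*$ the set $\cU_T$ has compact closure and $\|F\|_T$ is continuous in $T$. Hence \eqref{boot} holds for every finite $T\le T_*$.

If $T_*$ were finite, then $F$ and $DF$ would be bounded by \eqref{phys} and Proposition \ref{prop:local}(b). This contradicts Proposition \ref{prop:local}(c). So $T_*=\infty$ and all previous estimates hold for all time.

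By \eqref{sigma}, \eqref{FFt} and Proposition \ref{prop:field},
\[
|F|\les(t+|x|)^{-1}\big((t-|x|)^{-3}+\vep(t-|x|)^{-1}\big)\qquad\text{for }|x|\le R+t-t_0 .
\]
In this region $t-|x|$ is comparable to $1+|t-t_0-|x||$, so we obtain \eqref{refined}. Outside this region the field is Coulomb and $f=0$. The bound for the density follows by summing Proposition \ref{prop:density} over $k$. This proves (i).

\medskip
\noindent\emph{Modified scattering.} We pass to the radial gauge centered at $(t_0,0)$. In the translated time, the correction \eqref{defC} is
\[
\cC(t,v,q)=-\int_{t_0}^t(s-t_0)\,\cA\big(s,(s-t_0)\hat v,v,q\big)\,ds .
\]
The stated bound for $\cC$ follows from \eqref{refined}, since $|\cA|\les|F|/v^0$ and $1-|\hat v|\ge1/(2(v^0)^2)$.

Fix $k$. In the rest of the proof the implicit constants may depend on $k$. The set $\cK_P$ is convex and contains $(t_0,0)$. So \eqref{radial} and \eqref{onK} give
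\begin{equation}\label{Arad}
|A|\les t^{-1}\ln t,\qquad |\pa F|\les t^{-3+\al}\qquad\text{on }\cK_P .
\end{equation}
For $v^0\le C_*P$ the ray $(s,(s-t_0)\hat v)$ lies in $\cK_P$, and hence
\begin{equation}\label{dC}
|\nabla_v\cC|\les t^\al,\qquad |\nabla_q\cC|\les\ln t .
\end{equation}
Consider a characteristic of size $P$. The gauge condition gives $t(A_0+\hat V\cdot A)=t_0A_0-W\cdot A$. By Lemma \ref{lem:V} and \eqref{Arad},
\[
|Q'|\les t^{-2}\ln^2t,\qquad |V'|\les t^{-2}.
\]
The modified position $Y=X-(t-t_0)\hat V-\cC(t,V,Q)$ satisfies
\[
Y'=-(t-t_0)\big(\cA(t,X,V,Q)-\cA(t,(t-t_0)\hat V,V,Q)\big)-V'\cdot\nabla_v\cC-Q'\cdot\nabla_q\cC .
\]
As $|X-(t-t_0)\hat V|\les\ln t$, we deduce from \eqref{Arad} and \eqref{dC} that
\begin{equation}\label{speed}
|Y'|+|V'|+|Q'|\les t^{-2+2\al}.
\end{equation}

Now set
\[
f_k^\sharp(t,x,v,q)=f_k\big(t,x+(t-t_0)\hat v+\cC(t,v,q),v,q\big).
\]
A unit direction at a point of the support of $f_k^\sharp$ corresponds to a direction $(\dot x,\dot v,\dot q)$ for $f_k$ with
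\[
|\dot x-t(\dot v\cdot\nabla_v)\hat v|\les t^\al,\qquad |\dot v|+|\dot q|\les1,\qquad |\dot x\cdot A|\les\ln t .
\]
So \eqref{df} gives $|\nabla_{x,v,q}f_k^\sharp|\les t^{2\al}$. The function $f_k^\sharp$ is constant along the curves $(Y,V,Q)$. By \eqref{speed}, its support stays in a fixed compact set and
\[
|\pa_tf_k^\sharp|\les t^{-2+4\al}=t^{-3/2}.
\]
Hence $f_k^\sharp(t)$ converges as $t\to\infty$, uniformly and in $L^1$.

Finally, the norms $\|f_k^\sharp(t)\|_{L^\infty}$ and $\|f_k^\sharp(t)\|_{L^1}$ do not depend on $t$, and both are summable in $k$ by the assumption on $f_0$. Therefore $\sum_kf_k^\sharp(t)$ converges uniformly and in $L^1$ to a continuous function $f_\infty$. Translating time back gives (ii), and Theorem \ref{thm:main} is proved. \qed

\end{document}
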